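\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{tikz}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\scalar}[2]{\langle #1 , #2 \rangle}
\newtheorem{Tw}{Theorem}[section]
\newtheorem{Wn}[Tw]{Corollary}
\newtheorem{lem}[Tw]{Lemma}

\title{Abhyankar's local problem is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We consider Galois extensions of $k[\![x_1,\dots,x_n]\!]$ that are unramified
outside $x_1\cdots x_r=0$, where $k$ is an algebraically closed field.
In characteristic zero their groups are given by the Abhyankar--Jung theorem.
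We show that in every positive characteristic, and for any fixed $n\geq r\geq 3$,
no algorithm decides whether a given finite group occurs. Hence Abhyankar's
local conjecture on fundamental groups has no effective correction.
\end{abstract}

\section{Introduction}

\textbf{Notation.}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$.
For $1\leq r\leq n$ we put
$$R_n=k[\![x_1,\dots,x_n]\!],\qquad
U_{n,r}=\operatorname{Spec}R_n[(x_1\cdots x_r)^{-1}].$$
We write $x^a$ for the monomial with exponent $a\in\bZ^n$,
$\scalar{a}{w}$ for $\sum a_iw_i$, and $\Sym_d$ for the symmetric group.
If $G$ is a finite group, $p(G)$ is the subgroup generated by its $p$-subgroups.

\medskip
Let us first recall the problem. A finite extension of the fraction field of
$R_n$ is \emph{quasi-ordinary} if the normalization of $R_n$ in it is \'etale
over $U_{n,r}$. The basic example is the splitting field of a Weierstrass
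polynomial whose discriminant is a unit times a monomial in $x_1,\dots,x_r$.
Following Abhyankar, let $\pi_A(U_{n,r})$ be the class of Galois groups of
quasi-ordinary extensions, that is, of finite quotients of $\pi_1(U_{n,r})$.

In characteristic zero the Abhyankar--Jung theorem says that these are the
abelian groups with at most $r$ generators. That theorem can be proved with
Newton polyhedra \cite{PR}, and the related factorization theorems of
\cite{RS} and \cite{GH} hold over every field. What takes the place of the
Abhyankar--Jung theorem itself in characteristic $p$?

The question goes back to 1955, when Abhyankar found that non-solvable groups
occur \cite{Ab55}. He later conjectured that for $n\geq2$ a group $G$ lies in
$\pi_A(U_{n,r})$ exactly when $G/p(G)$ is abelian with at most $r$ generators
\cite{Ab97}. This is true for $r=1$ \cite{HS} and false for $r\geq2$ \cite{HP},
which leaves the problem of finding the right description; see the survey
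\cite{HOPS}. Our main result is that for $r\geq 3$ there is no effective one.

\begin{Tw}\label{t1}
Fix $k$ and $n\geq r\geq3$. There is no algorithm that decides, from the
multiplication table of a finite group $G$, whether $G\in\pi_A(U_{n,r})$.
\end{Tw}

The ring is fixed here, and the only input is a finite group. The theorem
follows from a reduction that is uniform in $k$, $n$ and $r$.

\begin{Tw}\label{t2}
There is an algorithm that takes a prime $p$, a finite simplicial complex $L$
and a simple closed edge path $\omega$ in $L$, and returns a finite list of
finite groups with the following property. For every algebraically closed field
$k$ of characteristic $p$ and all $n\geq r\geq3$, the loop $\omega$ is
contractible in $L$ if and only if some group on the list belongs to
$\pi_A(U_{n,r})$.
\end{Tw}

Even an infinite sequence of obstructions cannot repair the conjecture.

\begin{Wn}\label{w1}
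Let $n\geq r\geq3$. Suppose that an algorithm enumerates decidable conditions
on a finite group, each of which holds for all groups in $\pi_A(U_{n,r})$.
Then infinitely many finite groups satisfy all these conditions and do not
belong to $\pi_A(U_{n,r})$.
\end{Wn}

The proof takes place on the triangle of weights
$$\Sigma=\{\,w\in\bR_{\geq0}^3: w_1+w_2+w_3=1\,\}.$$
A cover of $U_{3,3}$ has an inertia group at the monomial valuation given by
each interior point of $\Sigma$. We build a group in which the tame parts of
these inertia groups name vertices of $L$, so that every cover gives a map
$\Sigma\to L$. Six Artin--Schreier equations, attached to the corners and the
dashed lines of Figure~1, make the boundary of $\Sigma$ run along $\omega$.
The main step is the converse, which turns a continuous map into a cover with
a group chosen \emph{before} the map is known. It rests on a local-to-global
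principle, Theorem~\ref{t3}.

\begin{center}
\begin{tikzpicture}[scale=0.8]
\fill[black!20] (0,0)--(0.8,0)--(0.4,0.693)--cycle;
\fill[black!20] (4,0)--(3.2,0)--(3.6,0.693)--cycle;
\fill[black!20] (2,3.464)--(1.6,2.771)--(2.4,2.771)--cycle;
\draw[very thick] (0,0)--(4,0)--(2,3.464)--cycle;
\draw[dashed] (0.5,0.866)--(3.5,0.866);
\draw[dashed] (3,0)--(1.5,2.598);
\draw[dashed] (1,0)--(2.5,2.598);
\node[right] at (3.6,0.866) {$w_3=1/4$};
\node[right] at (2.4,3.1) {$w_3\geq4/5$};
\node at (2,-0.6) {Fig.\ 1};
\end{tikzpicture}
\end{center}

\section{Proofs}

Let $\ell$ be the least prime greater than $p$, let $\mu\subset k^{\times}$ be
the group of $\ell$-th roots of unity, and put $A=\mu^3$. We identify $\mu$ with
$\bZ/\ell$, so the finite groups and sets constructed below depend on $p$ but
not on $k$. An \emph{$\ell$-element} is an element whose order is a power of
$\ell$.

A \emph{framed group} is a finite group $G$ with a surjective homomorphism
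$\chi\colon G\to A$. Homomorphisms of framed groups commute with $\chi$. If $G$
is framed and $E$ is a finite group, then $G\times E$ is framed through $G$.
A subgroup $B\subset G$ is \emph{toral} if it is an abelian $\ell$-group with
three generators and $\chi(B)=A$. Images and conjugates of toral subgroups are
toral. Let $S$ be a finite $G$-set. A homomorphism of framed groups $G^+\to G$
\emph{forces} $S$ if every toral subgroup of $G^+$ has a fixed point in $S$.

\medskip
We shall construct covers over the affinoid algebra
$$\cA=k(\!(t)\!)\langle x_1,x_2,x_3\rangle/(x_1x_2x_3-t),\qquad |t|=e^{-1},$$
and pull them back along the homomorphism $\cA\to\cO(U_{n,r})$ given by
$x_i\mapsto x_i$, $t\mapsto x_1x_2x_3$. Let $X$ be the Berkovich spectrum of
$\cA$ \cite{Be90}. The functions $-\log|x_i|$ define a continuous map
$X\to\Sigma$, and $-\log|x^a|=\scalar{a}{w}$ at every point over $w$. If $Y$ is
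a space over $X$ and $V\subset\Sigma$, then $Y_V$ is the preimage of $V$.

A \emph{polygon} is a subset of $\Sigma$ defined by finitely many inequalities
$\scalar{a}{w}\geq0$ with $a\in\bZ^3$. Every weak affine inequality with
rational coefficients has this form on $\Sigma$. A finite union
$V=\bigcup P_i$ of polygons is \emph{scattered} if any two of the $P_i$ lie on
opposite sides of a line $\scalar{a}{w}=0$, $a\in\bZ^3$, that misses $V$.
For a polygon $P$ the space $X_P$ is a Weierstrass domain, so $\cA$ is dense in
its algebra $\cA_P$. For a scattered set $V$ the space $X_V$ is affinoid with
algebra $\cA_V=\prod\cA_{P_i}$. These algebras and their finite \'etale
extensions are reduced, and we give them the supremum norm. If $\|h\|<1$, then
$1+h$ is an $\ell$-th power.

Finite \'etale covers of an affinoid space correspond to finite \'etale algebras
over its ring, and a finite topological covering of a Berkovich space is
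canonically a finite \'etale cover; see \cite{Be93} and \cite[\S2]{dJ}.

Groups act on torsors from the left, and products of torsors are taken over the
base. Let $\cK\to X$ be the $A$-torsor of $\ell$-th roots of $x_1,x_2,x_3$.
For a framed group $G$, a \emph{framed} $G$-torsor is a $G$-torsor $Y$ with a
$\chi$-equivariant $X$-morphism to $\cK$. Given $H\to G$, we say that $Y$
\emph{lifts} to $H$ if some $H$-torsor over the same base maps equivariantly
to $Y$. An \emph{$S$-section} of $Y$ over $V$ is a locally constant
$G$-equivariant map $Y_V\to S$. An $S$-section \emph{near} $w$ is one over a
polygon that is a neighborhood of $w$ in $\Sigma$. A torsor that lifts to a
subgroup $H\subset G$ has a $G/H$-section.

\medskip
The first two lemmas extend covers from $X_V$ to $X$.

\begin{lem}\label{l:dense}
Let $V$ be scattered. The fractions $a/c$, where $a,c\in\cA$ and $c$ is
invertible in $\cA_V$, are dense in $\cA_V$.
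\end{lem}

\begin{proof}
The closure of the set of fractions is a ring. Suppose that the line
$\scalar{b}{w}=0$ misses $V$. Then $1+x^{Nb}$ is invertible in $\cA_V$. As
$N\to\infty$, its inverse tends to the idempotent that equals $1$ exactly where
$\scalar{b}{w}>0$. The idempotent of each factor $\cA_{P_i}$ is a product of
such idempotents, and $\cA$ is dense in each factor.
\end{proof}

\begin{lem}\label{l:ext}
Let $V$ be scattered and let $W\to X_V$ be finite \'etale of degree $m$. There
is a finite \'etale cover $Z\to X$ of degree $p^{2m+6}$ such that $W$ is
isomorphic over $X_V$ to an open and closed subspace of $Z_V$.
\end{lem}

\begin{proof}
Let $\cB$ be the algebra of $W$. For $e\in\cB^s$ write $e^p=(e_i^p)_i$.
We use the following observation twice.

\begin{itemize}
\item[$(*)$] Let $\Phi\colon\cB^s\to\cB^s$ be a polynomial map with
$e=\Phi(e^p)$. If a polynomial map $\Phi'$ of bounded degree has coefficients
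close enough to those of $\Phi$, then $e'=\Phi'(e'^p)$ has a solution as close
to $e$ as we wish.
\end{itemize}
Indeed, on the ball $\|z\|\leq\delta$ the map $z\mapsto\Phi'(e^p+z^p)-e$ has
Lipschitz constant $O(\delta^{p-1})$. It is therefore a contraction of this
ball when $\delta$ is small and $\Phi'$ is close to $\Phi$.

A projective module of rank $m$ over a Noetherian ring of dimension $2$ is
generated by $q=m+2$ elements \cite{Fo}. Let $e_1,\dots,e_q$ generate the
$\cA_V$-module $\cB$. By the open mapping theorem, all sufficiently close
$q$-tuples generate it too. Since $\cB$ is \'etale, its relative Frobenius is an
isomorphism. Thus the $e_j^p$ also generate $\cB$, and
$e_i=\sum_j b_{ij}e_j^p$ with $b_{ij}\in\cA_V$. By Lemma~\ref{l:dense} and
$(*)$ we may assume that $b_{ij}=a_{ij}/c^p$, where $a_{ij},c\in\cA$ and $c$ is
invertible in $\cA_V$.

Now $(1/c,e_1,\dots,e_q)$ solves the system
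\begin{align*}
z_0&=c^{p-1}z_0^p+\varepsilon z_0^{p^2},\\
z_i&=\sum_{j=1}^q a_{ij}z_0^pz_j^p+\varepsilon z_i^{p^2}\qquad(1\leq i\leq q)
\end{align*}
for $\varepsilon=0$. Take $\varepsilon=t^N$ with $N$ large. By $(*)$ the system
still has a solution whose coordinates generate $\cB$.

Let $Z\to X$ be defined by this system. Up to a unit, the first equation is
monic of degree $p^2$ in $z_0$. In the variables $z_1,\dots,z_q$, the $i$-th
equation has leading form a unit times $z_i^{p^2}$. Hence the algebra of $Z$ is
free over $\cA$ of rank $p^{2(q+1)}=p^{2m+6}$. The Jacobian matrix is the
identity, so $Z$ is \'etale. Our solution gives a closed immersion
$W\to Z_V$, which is open because both spaces are \'etale over $X_V$.
\end{proof}

The next two lemmas separate subsets of $\Sigma$ by means of one fixed group.

\begin{lem}\label{l:sep}
Let $E=(\Sym_{p\ell})^3$. There are explicit nonempty finite
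$(A\times E)$-sets $T_0$, $T_1$ with the following properties.
\begin{itemize}
\item[(a)] No $\ell$-element $g\in A\times E$ with $\chi(g)\neq1$ has fixed
points in both $T_0$ and $T_1$.
\item[(b)] Let the polygons of a scattered set $V$ be divided into two classes,
with unions $V_0$ and $V_1$. There is an $E$-torsor $Z$ over $X$ such that
$\cK\times Z$ has a $T_\epsilon$-section over $V_\epsilon$ for $\epsilon=0,1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $T_\epsilon$ be the set of triples $(\tau_1,\tau_2,\tau_3)$ of maps
$\{1,\dots,p\ell\}\to\mu$ all of whose fibers have $p$ elements. Let
$(\alpha,\sigma)\in A\times E$ act by
$\tau_i\mapsto\alpha_i^{\epsilon}\cdot(\tau_i\circ\sigma_i^{-1})$.

If an $\ell$-element $(\alpha,\sigma)$ fixes a point of $T_0$, then each
$\sigma_i$ lies in a copy of $(\Sym_p)^\ell$. As $\ell>p$, this gives
$\sigma=1$. If it also fixes a point of $T_1$, then $\alpha=1$. This proves~(a).

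For (b), fix $i\in\{1,2,3\}$. Let $\xi\in\cA_V$ be the unit equal to
$x_i^\epsilon$ over $V_\epsilon$. By Lemma~\ref{l:dense} there is a fraction
$a/c$ with $\|a/(c\xi)-1\|<1$. Put $g_i=t^{-\ell N}ac^{\ell-1}\in\cA$. Then
$g_i=\xi h^\ell$ for a unit $h\in\cA_V$, and $|g_i|>1$ everywhere on $X_V$ if
$N$ is large. The monic polynomial
$$(z^\ell-g_i)^p+z$$
has derivative $1$. Let $Z$ be the $E$-torsor of orderings
$(z_{ij})_{1\leq j\leq p\ell}$ of the roots of these three polynomials.

On $(\cK\times Z)_{V_\epsilon}$ the function $y=(x_i^{1/\ell})^{\epsilon}h$
satisfies $y^\ell=g_i$. The $z_{ij}/y$ are the roots of
$(z^\ell-1)^p+y^{1-p\ell}z$, and at every point this polynomial reduces to
$\prod_{\zeta\in\mu}(z-\zeta)^p$. Let $\tau_i(j)$ be the unique $\zeta\in\mu$
with $|y/z_{ij}-\zeta|<1$. Then $(\tau_1,\tau_2,\tau_3)$ is a locally constant
equivariant map to $T_\epsilon$.
\end{proof}

\begin{lem}\label{l:sep2}
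There are explicit nonempty finite $(A\times E^5)$-sets $T_0'$, $T_1'$ with
the following properties.
\begin{itemize}
\item[(a)] No $\ell$-element $g$ with $\chi(g)\neq1$ has fixed points in both
$T_0'$ and $T_1'$.
\item[(b)] For any disjoint closed sets $D_0,D_1\subset\Sigma$ there is an
$E^5$-torsor $Z$ over $X$ such that $\cK\times Z$ has a $T'_\epsilon$-section
near every point of $D_\epsilon$, for $\epsilon=0,1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $T_\epsilon^{(j)}$ be $T_\epsilon$ with the action through $A$ and the
$j$-th factor of $E^5$. Put
$$T'_\epsilon=\coprod_{J\subset\{1,\dots,5\},\ |J|=3}\ \prod_{j\in J}
T_\epsilon^{(j)}.$$
Any two of the sets $J$ meet, so (a) follows from Lemma~\ref{l:sep}(a).

Let $V^j$ be the set of $w\in\Sigma$ such that both $Nw_1$ and $Nw_2$ are at
distance at least $1/20$ from $j/5+\bZ$. This set is scattered, and for large
$N$ none of its polygons meets both $D_0$ and $D_1$. Put the polygons that meet
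$D_0$ in class $0$ and the others in class $1$. Lemma~\ref{l:sep}(b) gives five
$E$-torsors, and we let $Z$ be their product. A real number is within $1/20$ of
$j/5+\bZ$ for at most one $j$. So every $w\in\Sigma$ is interior to $V^j$ for
at least three values of $j$, and (b) follows.
\end{proof}

For $N\geq2$ and $\nu\in\{1,2\}$ we cover $\Sigma$ by the \emph{strips}
$$\Sigma^\nu_j=\{\,w\in\Sigma: j-\tfrac14\leq Nw_\nu\leq j+\tfrac54\,\},
\qquad 0\leq j<N.$$
The strips with even $j$ form a scattered set, and so do those with odd $j$.
In the next lemma it is essential that $G^+$ does not depend on $N$.

\begin{lem}\label{l:strip}
Given a framed group $G$ and a nonempty finite $G$-set $S$, one can compute a
homomorphism $G^+\to G$ that forces $S$ and has the following property. For any
polygon $P$ and any $N$ and $\nu$, a framed $G$-torsor over $X_P$ that has an
$S$-section over each $P\cap\Sigma^\nu_j$ lifts to $G^+$.
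\end{lem}

\begin{proof}
The group $G_0=G\times E$ acts on the following finite connected graph $\cG$.
Its vertices are the pairs $(s_0,s_1)\in S\times S$ and the symbols
$[s]_0$, $[s]_1$ for $s\in S$. For $\epsilon=0,1$, the edges \emph{of type
$\epsilon$} are the triples $(s_0,s_1,\tau)\in S\times S\times T_\epsilon$.
Such an edge joins $(s_0,s_1)$ to $[s_\epsilon]_\epsilon$.

Let $F_0=\pi_1(\cG)$ and $F_{i+1}=F_i^\ell[F_i,F_i]$. Let $\cG_i\to\cG$ be the
finite Galois covering that belongs to $F_i$. Let $G_i$ be the group of pairs
$(g,\tilde g)$, where $g\in G_0$ and $\tilde g$ is an automorphism of $\cG_i$
over the action of $g$. The subgroups $F_i$ are characteristic, so we obtain a
computable tower of framed groups with exact sequences
$$1\longrightarrow F_0/F_i\longrightarrow G_i\longrightarrow G_0
\longrightarrow1.$$

\emph{Step 1: for some $i$, the map $G_i\to G$ forces $S$.}
Suppose not, and put $\Gamma=\bZ_\ell^3$. For every $i$ there is a continuous
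homomorphism $\Gamma\to G_i$ such that $\Gamma$ maps onto $A$ and has no fixed
point in $S$. These homomorphisms form an inverse system of nonempty finite
sets. Hence there is such a homomorphism $\rho\colon\Gamma\to\varprojlim G_i$.

An open subgroup of $\Gamma$ is mapped into the free pro-$\ell$ group
$\varprojlim F_0/F_i$. Closed subgroups of a free pro-$\ell$ group are free
\cite[I.4.2]{Se}, so the abelian ones are procyclic. Thus $\ker\rho\neq0$, and
there is $\gamma\in\Gamma\setminus\ell\Gamma$ such that $\rho(\gamma)$ has finite
order. Since $\Gamma/\ell\Gamma\to A$ is an isomorphism, the image of $\gamma$
in $A$ is not $1$.

The group $\Gamma$ acts on the compact space $\hat\cG=\varprojlim\cG_i$. This
space has the \v Cech cohomology of a point with coefficients in $\bF_\ell$,
because $\varinjlim\operatorname{Hom}(F_i,\bF_\ell)=0$. By Smith's theorem, the
fixed set of a finite $\ell$-group acting on a compact space with this property
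has the same property \cite[III.7]{Br}. So the fixed set of $\gamma$ in
$\hat\cG$ is nonempty and connected. It is $\Gamma$-invariant since $\Gamma$ is
abelian. Let $Q$ be its image in $\cG$.

By Lemma~\ref{l:sep}(a) there is $\epsilon$ such that $\gamma$ has no fixed point
in $T_\epsilon$. Then $Q$ misses the open edges of type $\epsilon$. Delete these
edges. The components of what remains are the isolated vertices $[s]_\epsilon$
and the stars of the vertices $[s]_{1-\epsilon}$, so they form the $G_0$-set
$S\sqcup S$. The component that contains $Q$ is $\Gamma$-invariant. Thus
$\Gamma$ fixes a point of $S$, a contradiction.

We let $G^+$ be the first $G_i$ for which $G_i\to G$ forces $S$. It is found by
testing $i=0,1,2,\dots$ in turn.

\emph{Step 2: lifting.}
Let $Y$ be a torsor as in the statement. For $w\in\Sigma$ let $\delta(w)$ be the
distance from $Nw_\nu$ to $\{1,\dots,N-1\}$. If $\delta(w)>0$, let $\epsilon(w)$
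be the parity of the unique $j\in\{0,\dots,N-1\}$ with $j\leq Nw_\nu\leq j+1$.
The set $V=\{\delta\geq1/8\}$ is scattered, and $\epsilon$ divides its polygons
into two classes. Let $Z$ be given by Lemma~\ref{l:sep}(b).

The $G_0$-torsor $Y'=Y\times Z_P$ has $T_\epsilon$-sections $\tau_\epsilon$ over
$P\cap V_\epsilon$. It also has $S$-sections $s_0$ and $s_1$ over the parts of
$P$ covered by the even and by the odd strips. Both $s_0$ and $s_1$ are defined
where $\delta\leq1/4$. Send a point $y\in Y'$ over $w$, with
$\delta=\delta(w)$ and $\epsilon=\epsilon(w)$, to
\begin{itemize}
\item the vertex $(s_0(y),s_1(y))$, if $\delta\leq1/8$;
\item the point with parameter $8\delta-1$ on the edge
$(s_0(y),s_1(y),\tau_\epsilon(y))$, if $1/8\leq\delta\leq1/4$;
\item the vertex $[s_\epsilon(y)]_\epsilon$, if $\delta\geq1/4$.
\end{itemize}
This is a continuous $G_0$-equivariant map $Y'\to\cG$. The fiber product
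$Y'\times_{\cG}\cG_i$ is a topological covering of $Y'$ with group $F_0/F_i$,
hence a finite \'etale cover. The group $G_i$ acts on it over $X_P$. By the
exact sequence above, the action is simply transitive on geometric fibers. This
is the required lift.
\end{proof}

We can now prove the local-to-global principle.

\begin{Tw}\label{t3}
Given a framed group $G$ and a nonempty finite $G$-set $S$, one can compute a
homomorphism $G^+\to G$ that forces $S$ and has the following property. Every
framed $G$-torsor over $X$ that has an $S$-section near each point of $\Sigma$
lifts to $G^+$.
\end{Tw}

\begin{proof}
Let $H\to G$ be given by Lemma~\ref{l:strip} for $(G,S)$. Put $m=|H|$ and
$d=p^{2m+6}$. Embed $J=H\times\Sym_{d-m}$ in $G\times\Sym_d$ as follows. The map
to $G$ comes from $H\to G$. In $\Sym_d$, the group $H$ permutes $m$ letters by
left translation and $\Sym_{d-m}$ permutes the remaining ones. Let
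$G'=G\times\Sym_d\times\Sym_d$. Let $S'$ be the disjoint union of two copies of
$(G\times\Sym_d)/J$, on which $G'$ acts through its two projections to
$G\times\Sym_d$. Let $G^+\to G'$ be given by Lemma~\ref{l:strip} for $(G',S')$.

Let $B\subset G^+$ be toral. It fixes a point of $S'$, so one of its two images
in $G\times\Sym_d$ is conjugate to a subgroup of $J$. Projecting $J$ to $H$, we
see that a conjugate of the image of $B$ in $G$ is the image of a toral subgroup
of $H$. Hence $B$ fixes a point of $S$, and $G^+\to G$ forces $S$.

Let $Y$ be a torsor as in the statement. By compactness there is $N$ such that
$Y$ has an $S$-section over every $\Sigma^1_i\cap\Sigma^2_j$. Apply
Lemma~\ref{l:strip} with $P=\Sigma^1_i$ and $\nu=2$. It shows that $Y$ lifts to
$H$ over each $\Sigma^1_i$. So for $\epsilon=0,1$ we have an $H$-torsor
$W_\epsilon$ that lifts $Y$ over the scattered set
$V_\epsilon=\bigcup_{i\equiv\epsilon\bmod 2}\Sigma^1_i$.

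By Lemma~\ref{l:ext} there is a cover of $X$ of degree $d$ whose restriction to
$X_{V_\epsilon}$ has the form $W_\epsilon\sqcup W'_\epsilon$. Let $Z_\epsilon$
be the $\Sym_d$-torsor of orderings of its fibers. A geometric point $y$ of
$W_\epsilon$ orders its own fiber by $h\mapsto h^{-1}y$. Therefore the product
of $W_\epsilon$ with the torsor of orderings of $W'_\epsilon$ is a lift of
$(Y\times Z_\epsilon)_{V_\epsilon}$ to $J$. It follows that the $G'$-torsor
$Y\times Z_0\times Z_1$ has an $S'$-section over each $\Sigma^1_i$. By
Lemma~\ref{l:strip} with $P=\Sigma$ and $\nu=1$, it lifts to $G^+$.
\end{proof}

The following covers will control the boundary of $\Sigma$. Let $u=x^a$ with
$a\in\bZ^3\setminus\ell\bZ^3$, and define $Y(u)\to X$ by
$$y^p-y=u,\qquad z_j^\ell=y+j\quad(j\in\bF_p).$$
The $y+j$ are units, since their product is $u$. So $Y(u)$ is a torsor under the
group $M=\mu^{\bF_p}\rtimes\bF_p$ of transformations
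$(y,z_j)\mapsto(y+s,\zeta_jz_{j+s})$. The center of $M$ is the diagonal
$\mu\subset\mu^{\bF_p}$. Put
$$\sC=\mu^{\bF_p}/\mu,\qquad \sN(u)=(A\times M)/A_u .$$
Here $M$ acts on $\sC$ by the same formula as on $(z_j)$, and $A_u$ is the graph
of the homomorphism $A\to\mu^{\bF_p}$, $\alpha\mapsto(\alpha^a,1,\dots,1)$.

\begin{lem}\label{l:mark}
{\rm(a)} A toral subgroup of $A\times M$ that fixes a point of $\sC$ has central
image in $M$. One that fixes a point of $\sN(u)$ has non-central image.

{\rm(b)} The torsor $\cK\times Y(u)$ has a $\sC$-section near $w$ if
$\scalar{a}{w}<0$, and an $\sN(u)$-section near $w$ if $\scalar{a}{w}>0$.
\end{lem}

\begin{proof}
(a) An $\ell$-subgroup of $M$ lies in $\mu^{\bF_p}$ and acts on $\sC$ by
translations. This gives the first claim. A toral subgroup that fixes a point
of $\sN(u)$ is conjugate to $A_u$, whose image in $M$ is not central.

(b) Where $|u|>1$ we have $|y|>1$, so $|(z_j/z_0)^\ell-1|<1$. Let
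$\zeta_j\in\mu$ be determined by $|z_j/z_0-\zeta_j|<1$. The class of $(\zeta_j)$
is a $\sC$-section.

Let $P$ be a polygon over which $|u|<1$. Then $y^p-y=u$ has a solution
$y\in\cA_P$ with $\|y\|<1$, and for $j\neq0$ the element $y+j$ has an $\ell$-th
root $z_j\in\cA_P$. Putting $z_0=x^{a/\ell}/\prod_{j\neq0}z_j$, we get a
morphism $\cK_P\to Y(u)_P$. Its graph is a lift of $(\cK\times Y(u))_P$ to $A_u$.
\end{proof}

\medskip
We turn to what can be read off from an arbitrary cover of $U_{n,r}$. Let
$f=\sum c_ax^a$ be a nonzero element of $\cO(U_{n,r})$. Its Newton polyhedron
$\Delta(f)$ is the convex hull of $\{a:c_a\neq0\}+\bR_{\geq0}^n$. It has finitely
many vertices. For $w\in\bR_{>0}^n$ the formula
$$v_w(f)=\min_{a\in\Delta(f)}\scalar{a}{w}$$
defines a valuation of the fraction field, and $v_w(f)$ is continuous in $w$.
Call $w$ \emph{generic} if its coordinates are linearly independent over $\bQ$.
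Then $v_w$ has residue field $k$ and value group isomorphic to $\bZ^n$. We need
three standard facts.

\begin{itemize}
\item[(i)] The ring $\cO(U_{n,r})$ is factorial, and the units of $R_n$ are
$\ell$-th powers. So every homomorphism $\pi_1(U_{n,r})\to\mu$ is given by the
$\ell$-th root of a monomial.

\item[(ii)] Every homomorphism $\pi_1(U_{n,r})\to\bF_p$ is given by an equation
$y^p-y=f$ with $f$ \emph{reduced}. This means that each exponent of $f$ has a
negative coordinate and does not lie in $p\bZ^n$. To see this, discard the part
of $f$ that lies in $R_n$, using Hensel's lemma. The terms with exponents in
$p\bZ^n$ add up to some $h^p$, which we replace by $h$. The exponents are
bounded below, so finitely many repetitions of this step make $f$ reduced.

\item[(iii)] Let $v$ be a valuation of a field containing $k$, with residue
field $k$ and value group $\Lambda\cong\bZ^3$. Its absolute decomposition group
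has a normal pro-$p$ subgroup with quotient
$\operatorname{Hom}(\Lambda,\prod_{q\neq p}\bZ_q(1))$, and this description is
functorial in the valued field \cite[Ch.~5]{EP}.
\end{itemize}

Write $U=U_{3,3}$, and let $K$ be the fraction field of $R_3$. Vectors
$\lambda_1,\lambda_2,\lambda_3\in\bZ_{>0}^n$ define a morphism
$\theta_\lambda\colon U\to U_{n,r}$ by
$$\theta_\lambda^*(x^a)=x_1^{\scalar{a}{\lambda_1}}x_2^{\scalar{a}{\lambda_2}}
x_3^{\scalar{a}{\lambda_3}}.$$

\begin{lem}\label{l:three}
Let a surjection $\pi_1(U_{n,r})\to A$ and three surjections
$\pi_1(U_{n,r})\to\bF_p$ be given. For a suitable $\lambda$, all four remain
surjective after pulling back along $\theta_\lambda$.
\end{lem}

\begin{proof}
The first surjection is given by the $\ell$-th roots of
$x^{a_1},x^{a_2},x^{a_3}$, where the $a_j$ are linearly independent modulo
$\ell$. The others are given by nonzero reduced series $f_1,f_2,f_3$. For each
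$i$ there is a generic $w$ with $v_w(f_i)<0$. For all weights in an open cone
around $w$, the minimum on $\Delta(f_i)$ is negative and is attained only at one
vertex $b_i$. We have $b_i\notin p\bZ^n$. An open cone meets every class of
$\bZ^n$ modulo $p\ell$, so we can choose $\lambda_i$ in this cone with
$$\scalar{a_j}{\lambda_i}\equiv\delta_{ij}\pmod\ell,\qquad
\scalar{b_i}{\lambda_i}\not\equiv0\pmod p.$$
Then $\theta_\lambda^*(x^{a_j})$ is $x_j$ times an $\ell$-th power, and
$\theta_\lambda^*f_i$ has a pole of order prime to $p$ along $x_i=0$.
\end{proof}

Let $\varphi\colon\pi_1(U)\to G$ be a continuous homomorphism to a finite group.
For generic $w\in\bR^3_{>0}$ let $B_w$ be a Sylow $\ell$-subgroup of the image of
a decomposition group of $v_w$. It is defined up to conjugacy, and its formation
commutes with homomorphisms out of $G$.

\begin{lem}\label{l:cont}
Assume that $G$ is framed and $\chi\varphi$ is surjective. Then $B_w$ is toral
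for every generic $w$. Moreover, for every $w\in\bR_{>0}^3$ there is an
$\ell$-element $g$ with $\chi(g)\neq1$ that is conjugate to an element of
$B_{w'}$ for all generic $w'$ close to $w$.
\end{lem}

\begin{proof}
We may assume that $\varphi$ is surjective, so $G=\operatorname{Gal}(K'/K)$.
By (i), the fixed field of $\ker\chi$ is
$K(x_1^{1/\ell},x_2^{1/\ell},x_3^{1/\ell})$. For generic $w$ this extension is
totally ramified at $v_w$. Together with (iii) this shows that $B_w$ is toral.

Let $w$ be arbitrary. The value group of $v_w$ is generated by $w_1,w_2,w_3$ and
is not $\ell$-divisible, so the same extension is ramified at $v_w$. Hence an
inertia group over $v_w$ contains an $\ell$-element $g$ with $\chi(g)\neq1$.
Suppose that $g$ does not have the stated property. As $G$ is finite, there are
generic $w^{(j)}\to w$ and a toral subgroup $B$ that contains no conjugate of $g$
and stabilizes valuation rings $\cO_j\subset K'$ over all the $v_{w^{(j)}}$.

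Fix a nonprincipal ultrafilter, and let $\cO$ be the set of elements of $K'$ that
lie in $\cO_j$ for almost all $j$. This is a $B$-stable valuation ring. For
$0\neq f\in R_3$, almost all $w^{(j)}$ select the same vertex of $\Delta(f)$.
So every element of $K^\times$ has the form $cx^a(1+h)$ with $c\in k^\times$ and
$h$ in the maximal ideal of $\cO$. Thus $\cO\cap K$ has residue field $k$ and
value group $\bZ^3$. By (iii), the Sylow $\ell$-subgroups of the stabilizer $H$
of $\cO$ are abelian with at most three generators. A subgroup of such a group
that maps onto $A$ is the whole group. So $B$ is a Sylow $\ell$-subgroup of $H$.

By continuity, $v_w\geq0$ on $\cO\cap K$. Localize $\cO$ at the elements of
$\cO\cap K$ on which $v_w$ vanishes. The result is a valuation ring
$\cO'\supset\cO$ that lies over $v_w$. Its maximal ideal is contained in $\cO$,
so its inertia group stabilizes $\cO$. The inertia groups over $v_w$ are
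conjugate, and therefore $H$ contains a conjugate of $g$. By Sylow's theorem so
does $B$, a contradiction.
\end{proof}

\begin{lem}\label{l:conv}
Let $\varphi\colon\pi_1(U)\to M$ be a continuous homomorphism.
\begin{itemize}
\item[(a)] If the composite $\pi_1(U)\to\bF_p$ is nonzero, then $B_w$ is central
in $M$ for some generic $w$.
\item[(b)] There is an open convex set $\Omega\subset\bR^3_{>0}$, possibly empty,
such that for generic $w$ the group $B_w$ is non-central exactly when
$w\in\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
Let the composite be given by a reduced series $f$. The set
$\Omega_0=\{w\in\bR^3_{>0}: v_w(f)>0\}$ is an open convex cone; here
$v_w(0)=\infty$.

Let $w\notin\Omega_0$ be generic. Then $v_w(f)$ is negative and not divisible by
$p$ in the value group. So the image $H\subset M$ of the decomposition group maps
onto $\bF_p$. Its Sylow $p$-subgroup is normal by (iii), and
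$B_w=H\cap\mu^{\bF_p}$ is normal as well. These two subgroups therefore commute,
which makes $B_w$ central. If $f\neq0$, such a $w$ exists. This proves (a).

For (b) we show that centrality of $B_w$ does not depend on the generic point
$w\in\Omega_0$, so that $\Omega=\Omega_0$ or $\Omega=\emptyset$ will do. As
$\Omega_0$ is connected, it is enough to work near one of its points $w_0$.
Choose three linearly independent lattice vectors in $\Omega_0$ that span a cone
with $w_0$ in its interior. Multiply them by a large multiple of $\ell$ and add
the standard basis vectors. We get vectors $\lambda_1,\lambda_2,\lambda_3$ with
the same properties and with determinant prime to $\ell$.

Now $\theta_\lambda^*f\in R_3$. So the pullback $\varphi'$ of $\varphi$ along
$\theta_\lambda$ takes values in $\mu^{\bF_p}$, and by (i) it is given by
$\ell$-th roots of monomials. Hence, for every generic $w'$, the group $B_{w'}$
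of $\varphi'$ is the whole image of $\varphi'$. A generic $w$ close to $w_0$
equals $\sum w_i'\lambda_i$ with $w'$ generic, and then
$v_{w'}\circ\theta_\lambda^*=v_w$. The index of the value groups is prime to
$\ell$. By (iii), the group $B_w$ of $\varphi$ is conjugate to the group $B_{w'}$
of $\varphi'$, which does not depend on $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Cut $\omega$ at three vertices into arcs $L_1,L_2,L_3$, and replace $L$ by its
barycentric subdivision. Then any set of pairwise adjacent vertices spans a
simplex, and a simplex whose vertices lie in $L_i$ lies in $L_i$. The loop
$\omega$ is contractible if and only if
\begin{equation}\label{eq1}
\text{there is a continuous }\eta\colon\Sigma\to L\text{ with }
\eta(\{w_i=0\})\subset L_i\text{ for }i=1,2,3.
\end{equation}
Indeed, such a map sends the corners of $\Sigma$ to the three cut points, so its
restriction to the boundary is homotopic to $\omega$ up to orientation.

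\emph{The list of groups.}
For $i=1,2,3$ put
$$u_i=t^4x_i^{-5},\qquad u_i'=tx_i^{-4},\qquad\text{where }t=x_1x_2x_3.$$
The exponents of these monomials do not lie in $\ell\bZ^3$. Over $w\in\Sigma$ we
have $-\log|u_i|=4-5w_i$ and $-\log|u_i'|=1-4w_i$ (see Figure~1).

Let $G$ be the product of $A$, of six copies $M_i$, $M_i'$ of $M$, and of one
copy of $E^5$ for each pair $\{a,b\}$ of distinct non-adjacent vertices of $L$.
For such a pair let $T^{ab}$ and $T^{ba}$ be the sets $T_0'$ and $T_1'$ of
Lemma~\ref{l:sep2}, with $G$ acting through $A$ and the corresponding copy of
$E^5$. In the same way we regard as $G$-sets the set $\sN_i=\sN(u_i)$, attached
to $M_i$, and the sets $\sN_i'=\sN(u_i')$ and $\sC_i'=\sC$, attached to $M_i'$.
For a vertex $a$ put
$$S_a=\prod_{b}T^{ab}\times\prod_{i:\,a\notin L_i}\sC_i',$$
where $b$ runs over the vertices distinct from $a$ and not adjacent to it. Put
$$S=\Big(\coprod_aS_a\Big)\times\prod_{i=1}^3
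\Big(\sN_i\sqcup\prod_{j\neq i}\sN_j'\Big).$$
Compute $G^+\to G$ by Theorem~\ref{t3}, and let $\psi_i$ be the composite
$G^+\to M_i\to\bF_p$. The list consists of all subgroups of $G^+$ on which each
of $\chi,\psi_1,\psi_2,\psi_3$ is surjective. It depends only on $p$, $L$ and
$\omega$.

\emph{From a disc to a cover.}
Assume (\ref{eq1}). Precompose $\eta$ with the map $\Sigma\to\Sigma$ that sends
$w$ to the point proportional to $(\max(w_i-1/4,0))_i$. We may thus assume that
$\eta(w)\in L_i$ whenever $w_i\leq1/4$. Let $D_a$ be the set of $w$ for which
the barycentric coordinate of $\eta(w)$ at $a$ is at least as large as all the
others. These closed sets cover $\Sigma$. If $a$ and $b$ are distinct and not
adjacent, then $D_a\cap D_b=\emptyset$. If $a\notin L_i$, then $w_i>1/4$ on
$D_a$.

Let $Y$ be the product of $\cK$, of the six torsors $Y(u_i)$, $Y(u_i')$, and of
the torsors that Lemma~\ref{l:sep2} attaches to the pairs $(D_a,D_b)$. This is a
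framed $G$-torsor over $X$. Let $w\in\Sigma$, and choose $a$ with $w\in D_a$. By
Lemmas~\ref{l:sep2}(b) and~\ref{l:mark}(b), $Y$ has an $S_a$-section near $w$.
If $w_i<4/5$, it has an $\sN_i$-section near $w$. If $w_i\geq4/5$, then
$w_j<1/4$ for both $j\neq i$, and it has $\sN_j'$-sections near $w$. So $Y$ has
an $S$-section near every point, and it lifts to $G^+$.

Pull the lifted torsor back to $U_{n,r}$. We get a homomorphism
$\varphi\colon\pi_1(U_{n,r})\to G^+$. The composite $\chi\varphi$ is given by the
$\ell$-th roots of $x_1,x_2,x_3$, so it is surjective. The composite
$\psi_i\varphi$ is given by $y^p-y=u_i$, and it is surjective because $u_i$ has a
simple pole along $x_i=0$. Hence the image of $\varphi$ is on the list.

\emph{From a cover to a disc.}
Assume that a group on the list belongs to $\pi_A(U_{n,r})$. By
Lemma~\ref{l:three} there is $\varphi\colon\pi_1(U)\to G^+$ such that
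$\chi\varphi$ and all $\psi_i\varphi$ are surjective. For generic $w$ the group
$B_w$ is toral by Lemma~\ref{l:cont}, so it fixes a point of $S$. Choose a vertex
$a(w)$ such that $B_w$ fixes a point of $S_{a(w)}$. This time let $D_a$ be the
closure in $\bR^3_{>0}$ of the set of generic $w$ with $a(w)=a$. These finitely
many closed sets cover $\bR^3_{>0}$.

If $a$ and $b$ are distinct and not adjacent, then $D_a\cap D_b=\emptyset$.
Otherwise the element $g$ that Lemma~\ref{l:cont} attaches to a common point
would have fixed points in both $T^{ab}$ and $T^{ba}$, contrary to
Lemma~\ref{l:sep2}(a).

By Lemma~\ref{l:conv}(a) there are generic weights $w^{(1)},w^{(2)},w^{(3)}$
such that $B_{w^{(i)}}$ has central image in $M_i$. By Lemma~\ref{l:mark}(a)
this group fixes no point of $\sN_i$. Since it fixes a point of $S$, it fixes a
point of $\sN_j'$ for both $j\neq i$, and so its image in $M_j'$ is not central.
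Let $\Omega_j$ be the open convex set that Lemma~\ref{l:conv}(b) attaches to
$M_j'$. We have shown that $w^{(i)}\in\Omega_j$ for $i\neq j$. If
$w\in\Omega_j$ is generic, then $B_w$ fixes no point of $\sC_j'$, so
$a(w)\in L_j$. As $\Omega_j$ is open, it misses $D_a$ whenever $a\notin L_j$.

The affine map $\Sigma\to\bR^3_{>0}$, $w\mapsto\sum_iw_iw^{(i)}$, sends the side
$\{w_j=0\}$ into $\Omega_j$, by convexity. The preimages of the $D_a$ are compact
and cover $\Sigma$. Enlarge them slightly to open sets $O_a$, in such a way that
$O_a\cap O_b=\emptyset$ for distinct non-adjacent $a,b$, and $O_a$ misses
$\{w_j=0\}$ for $a\notin L_j$. A partition of unity subordinate to $(O_a)$, read
as barycentric coordinates, defines a map $\eta$ as in (\ref{eq1}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By the Novikov--Boone theorem there is a finitely presented group with
undecidable word problem \cite[Ch.~12]{Ro}. Given a word, attach one end of a
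cylinder to the presentation complex along this word, and triangulate the
result. The free end of the cylinder is a simple closed edge path. It is
contractible exactly when the word is trivial. By Theorem~\ref{t2}, an algorithm
for membership in $\pi_A(U_{n,r})$ would solve the word problem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{w1}]
Suppose that there are only finitely many such groups. Then the finite groups
outside $\pi_A(U_{n,r})$ are recursively enumerable, since all but finitely many
of them violate one of the conditions. In the previous proof a word is nontrivial
exactly when every group on its finite list lies outside $\pi_A(U_{n,r})$. So the
nontrivial words are recursively enumerable. The trivial words are too, and the
word problem is decidable, a contradiction.
\end{proof}

\section{Relation with known results}

For affine curves the corresponding question has a simple answer, which was
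conjectured by Abhyankar and proved by Raynaud \cite{Ra} and Harbater \cite{Ha}.

\begin{Tw}
Let $C$ be a smooth projective curve of genus $g$ over $k$ with $s\geq1$ points
removed. A finite group $G$ is a quotient of $\pi_1(C)$ if and only if $G/p(G)$
can be generated by $2g+s-1$ elements.
\end{Tw}

Harbater and Stevenson \cite{HS} proved the local conjecture for a smooth branch
divisor. Their result shows that Theorem~\ref{t1} fails for $r=1$.

\begin{Tw}
Let $n\geq2$. A finite group $G$ belongs to $\pi_A(U_{n,1})$ if and only if
$G/p(G)$ is cyclic.
\end{Tw}

For several branches Harbater and van der Put \cite{HP} found a further necessary
condition. Their paper, with its appendix by Guralnick, shows that for $r\geq2$
it is stronger than Abhyankar's.

\begin{Tw}
If $G\in\pi_A(U_{n,r})$, then $G=p(G)B$ for an abelian subgroup $B$ of order
prime to $p$ with at most $r$ generators.
\end{Tw}

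By Corollary~\ref{w1}, for $r\geq3$ neither this condition nor any effective
strengthening of it characterizes $\pi_A(U_{n,r})$. The idea of obtaining abelian
subgroups from valuations comes from \cite{HP}. Lemmas~\ref{l:cont}
and~\ref{l:conv} describe how these subgroups vary with the valuation.

\medskip
The starting point of this work was the following theorem of Gwo\'zdziewicz and
Hejmej \cite{GH}, which builds on \cite{RS} and holds over any field.

\begin{Tw}
Let $f$ be a power series, and let $e$ be a compact edge of $\Delta(f)$ that lies
in no compact face of higher dimension. Suppose that the sum of the terms of $f$
with exponents on $e$ splits into two coprime polynomials, one of which is
divisible by no variable. Then this splitting lifts to a factorization of $f$.
\end{Tw}

There the behavior of an equation on one face decides a global question. That
theorem is not used above. Theorem~\ref{t2} shows that for quasi-ordinary covers
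in characteristic $p$, the way in which the data at all weights fit together can
encode an arbitrary word problem.

\medskip
Two other ideas are borrowed. In Lemma~\ref{l:ext} an \'etale map is made finite
by adding $p$-th powers. This device goes back to Abhyankar. It was developed by
Kedlaya \cite{Ke} and, for affinoid spaces, by Achinger
\cite[Proposition~6.6.1]{Ac}. What we need from it is a bound on the degree that
does not depend on $V$. Step~1 of Lemma~\ref{l:strip} is a fixed point argument
of a kind familiar from the theory of groups acting on profinite trees \cite{Ri}
and from anabelian geometry \cite{PS}.

\medskip
Our argument leaves open the case $r=2$, where the weights form a segment, and
the global problem for complements of hyperplanes in projective space. It also
does not show that the covers constructed here come from single Weierstrass
polynomials with monomial discriminant.

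\begin{thebibliography}{99}

\bibitem{Ab55} S. S. Abhyankar, {\em On the ramification of algebraic functions},
Amer. J. Math. 77 (1955), 575--592.

\bibitem{Ab97} S. S. Abhyankar, {\em Local fundamental groups of algebraic
varieties}, Proc. Amer. Math. Soc. 125 (1997), 1635--1641.

\bibitem{Ac} P. Achinger, {\em Wild ramification and $K(\pi,1)$ spaces},
Invent. Math. 210 (2017), 453--499.

\bibitem{Be90} V. G. Berkovich, {\em Spectral theory and analytic geometry over
non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{Be93} V. G. Berkovich, {\em \'Etale cohomology for non-Archimedean
analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{Br} G. E. Bredon, {\em Introduction to compact transformation groups},
Academic Press, 1972.

\bibitem{EP} A. J. Engler and A. Prestel, {\em Valued fields}, Springer, 2005.

\bibitem{Fo} O. Forster, {\em \"Uber die Anzahl der Erzeugenden eines Ideals in
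einem Noetherschen Ring}, Math. Z. 84 (1964), 80--87.

\bibitem{GH} J. Gwo\'zdziewicz and B. Hejmej, {\em Loose edges}, arXiv preprint,
July 2018.

\bibitem{Ha} D. Harbater, {\em Abhyankar's conjecture on Galois groups over
curves}, Invent. Math. 117 (1994), 1--25.

\bibitem{HOPS} D. Harbater, A. Obus, R. Pries and K. Stevenson, {\em Abhyankar's
conjectures in Galois theory: current status and future directions},
Bull. Amer. Math. Soc. 55 (2018), 239--287.

\bibitem{HP} D. Harbater and M. van der Put, {\em Valued fields and covers in
characteristic $p$}, with an appendix by R. Guralnick, Fields Inst. Commun. 32
(2002), 175--204.

\bibitem{HS} D. Harbater and K. F. Stevenson, {\em Abhyankar's local conjecture
on fundamental groups}, in: Algebra, arithmetic and geometry with applications,
Springer, 2004, 473--485.

\bibitem{dJ} A. J. de Jong, {\em \'Etale fundamental groups of non-Archimedean
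analytic spaces}, Compositio Math. 97 (1995), 89--118.

\bibitem{Ke} K. S. Kedlaya, {\em More \'etale covers of affine spaces in positive
characteristic}, J. Algebraic Geom. 14 (2005), 187--192.

\bibitem{PR} A. Parusi\'nski and G. Rond, {\em The Abhyankar--Jung theorem},
J. Algebra 365 (2012), 29--41.

\bibitem{PS} F. Pop and J. Stix, {\em Arithmetic in the fundamental group of a
$p$-adic curve}, J. Reine Angew. Math. 725 (2017), 1--40.

\bibitem{Ra} M. Raynaud, {\em Rev\^etements de la droite affine en
caract\'eristique $p>0$ et conjecture d'Abhyankar}, Invent. Math. 116 (1994),
425--462.

\bibitem{Ri} L. Ribes, {\em Profinite graphs and groups}, Springer, 2017.

\bibitem{RS} G. Rond and B. Schober, {\em An irreducibility criterion for power
series}, Proc. Amer. Math. Soc. 145 (2017), 4731--4739.

\bibitem{Ro} J. J. Rotman, {\em An introduction to the theory of groups},
4th ed., Springer, 1995.

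\bibitem{Se} J.-P. Serre, {\em Galois cohomology}, Springer, 1997.

\end{thebibliography}
\end{document}
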